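\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amssymb, amsthm, mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\cube}{\{-1,1\}^n}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\title{A dimension-free Carleson--Hunt theorem for Riesz transforms on the Hamming cube and on $\Z^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
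\maketitle

\begin{abstract}
We prove that the dimension-free bound for the discrete Riesz vector on $\Omega=\cube$ or $\Omega=\Z^n$ remains true with a supremum over all characters $\chi$ of $\Omega$ inside the norm:
\[
\Big\|\sup_{\chi}\big|\vec R(\chi f)\big|\Big\|_{L^p(\Omega)}\lesssim (p-1)\,\|f\|_{L^p(\Omega)},\qquad 2\le p<\infty .
\]
The trivial character gives Lust-Piquard's inequality with the linear constant of Domelevo, Ivanisvili, Petermichl and Volberg. The case $\Omega=\Z$ is the Carleson--Hunt theorem. The range of $p$ and the order of growth in $p$ are optimal, and for $1<p<2$ we show that the norm of the maximal operator has exact order $n^{1/p-1/2}$. The proof selects frequencies along a random walk, which is read both forward and backward in time.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

Lust-Piquard \cite{LP98,LP04} proved by noncommutative methods that the Riesz vectors of $\cube$ and $\Z^n$ are bounded on $L^p$, $p\ge2$, uniformly in $n$. Junge--Mei--Parcet \cite{JMP18} extended this to cocycles on general groups. Recently Domelevo, Ivanisvili, Petermichl and Volberg \cite[Theorem 1.1]{DIPV26} found a Bellman function proof of
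\begin{equation}\label{eq:DIPV}
\|\vec Rf\|_{L^p(\Omega;\ell^2)}\le C(p-1)\|f\|_{L^p(\Omega)},\qquad 2\le p<\infty,
\end{equation}
and showed that linear growth in $p$ is necessary. D'Emilio \cite{DE26} then lowered the constant, on the cube to one asymptotic to $\sqrt{8/\pi}\,p$. For $1<p<2$ an example of Lamberton rules out a dimension-free bound. The optimal fractional substitute on the cube is due to Jiao--Luo--Zanin--Zhou \cite{JLZZ26} and Xu--Zhang \cite{XZ26}.

The symbol of $\vec R$ is singular at the trivial character. Multiplying $f$ by a character moves the singularity to another frequency, and \eqref{eq:DIPV} is unaffected. We show that one may even choose \emph{a different frequency at every point of $\Omega$}, with no loss in the dimension, in the range of $p$, or in the order of growth in $p$.

Estimates of this kind begin with Carleson \cite{Ca66} and Hunt \cite{Hu68}. Sj\"olin \cite{Sj71} treated singular integrals on $\R^n$, with constants depending on $n$. For the Euclidean Riesz vector that dependence can be removed by the method of rotations, in the form given by Pisier \cite{Pi88}. In the discrete setting the rotations used in \cite{LP98,LP04,JMP18} act on operator algebras, and do not reduce the problem to the scalar Carleson--Hunt theorem. We know of no earlier dimension-free bound for the discrete maximal operators considered here.

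\subsection{Modulated Riesz vector on the Hamming cube}

Give $\cube$ the uniform probability measure. Let $D_jf(x)=\frac12(f(x)-f(x^{(j)}))$, where $x^{(j)}$ is $x$ with its $j$-th sign reversed. Put $\Delta=\sum_jD_j$ and $\vec R=(D_j\Delta^{-1/2})_{j=1}^n$, with $\vec R1=0$. The characters are the $2^n$ Walsh functions $w_A(x)=\prod_{j\in A}x_j$, and we set
\[
\cC f(x)=\max_{A\subset\{1,\dots,n\}}\big|\vec R(w_Af)(x)\big| .
\]
Throughout, $|\cdot|$ applied to a vector is its Euclidean length.

\subsection{Modulated Riesz vector on \texorpdfstring{$\Z^n$}{Zn}}

Give $\Z^n$ the counting measure. Let $\nabla f(x)$ be the vector of the $2n$ differences $f(x\pm e_j)-f(x)$, and let $-\Delta f(x)$ be their sum. Put $\vec R=\nabla\Delta^{-1/2}$ and
\[
\cC f(x)=\sup_{\vartheta\in[0,1]^n}\big|\vec R(\chi_\vartheta f)(x)\big|,\qquad \chi_\vartheta(y)=e^{2\pi i\vartheta\cdot y}.
\]
For $n=1$ the first component of $\vec R$ is convolution with $-1/(\pi(y+\frac12))$, so $\cC$ is a discrete form of Carleson's operator.

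\subsection{Main theorem and the range \texorpdfstring{$p<2$}{p<2}}

\begin{theorem}[Dimension-free maximal estimate for $p\ge2$]\label{thm:main}
Let $\Omega=\cube$ or $\Omega=\Z^n$. For $2\le p<\infty$ and complex $f\in L^p(\Omega)$,
\[
\|\cC f\|_{L^p(\Omega)}\le C\,(p-1)\,\|f\|_{L^p(\Omega)},
\]
where $C$ is an absolute constant.
\end{theorem}

Since $\cC f\ge|\vec Rf|$, this contains \eqref{eq:DIPV}. For the same reason the factor $p-1$ has the optimal order, by \cite[Theorem 1.2 and Remark 1.3]{DIPV26}. We do not compute $C$, and claim no improvement of the numerical constants in \cite{DE26}. The remaining exponents are covered by the next result.

\begin{theorem}[Exact growth in the dimension for $1<p<2$]\label{thm:below}
Let $\Omega=\cube$ or $\Omega=\Z^n$, and $1<p<2$. With $C_p$ depending only on $p$,
\[
\tfrac16\,n^{\frac1p-\frac12}\le\|\cC\|_{L^p(\Omega)\to L^p(\Omega)}\le C_p\,n^{\frac1p-\frac12}.
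\]
\end{theorem}

For $\vec R$ itself on the cube this order is known; see \cite[Proposition 1.1]{JLZZ26}. Our lower bound uses only the trivial character. Thus, for every $1<p<\infty$, the supremum over characters costs at most a factor independent of $n$.

\begin{remark}[Truncations]
Both theorems also hold for $\sup_\chi\sup_{t\ge0}|e^{-t\Delta}\vec R(\chi f)|$. Indeed, this function is at most $\sup_te^{-t\Delta}\cC f$, and the semigroup maximal operator has norm at most $p/(p-1)$ on $L^p$ \cite{St70}.
\end{remark}

The proof does not assume the Carleson--Hunt theorem, but its plan comes from \cite{Ca66,Hu68}. One sorts local Fourier coefficients by size, counts the large ones by Bessel's inequality, replaces the given frequency by a nearby selected one, and discards an exceptional set. See \cite{De15} for an exposition, and \cite{FK26} for a recent one-dimensional proof that also argues pointwise off exceptional sets. Our representation of $\vec R$ is a discrete-time version of that of Gundy--Varopoulos \cite{GV79}. The identity \eqref{eq:score} is the Poisson counterpart of a formula used in \cite{IvHV20}, and the splitting in Section~\ref{sec:split} is modelled on Davis's decomposition \cite{Da70}. The step specific to high dimension is the correction of phases in Section~\ref{sec:phases}.

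\section{Preliminary results}

\subsection{Heat semigroup on a finite group}

Until Section~\ref{sec:proofs} we work on a finite abelian group $G$ with its uniform probability measure. Let $S$ be a finite family of elements of $G$ that is invariant, with multiplicities, under $s\mapsto-s$. Put
\[
\nabla_sf(x)=f(x+s)-f(x),\qquad \nabla=(\nabla_s)_{s\in S},\qquad L=-\sum_{s\in S}\nabla_s,\qquad H_\tau=e^{-\tau L}.
\]
Let $\vec R=\nabla L^{-1/2}$, taken to be $0$ on $\ker L$, and $\cC f=\max_{\chi\in\widehat G}|\vec R(\chi f)|$. For a character $\chi$ we have $L\chi=\psi(\chi)\chi$ with $\psi(\chi)=\frac12\sum_s|1-\chi(s)|^2$. Hence
\[
d(\theta,\chi)=\psi(\theta\bar\chi)^{1/2}
\]
is a pseudometric on $\widehat G$. Balls in $\widehat G$ are closed balls for $d$.

Let $(Q_s)_{s\in S}$ be independent Poisson variables of mean $\tau$, and put $Z=\sum_sQ_ss$ and $\xi_s=(Q_s-\tau)/\sqrt\tau$. Then $H_\tau g(y)=\E g(y+Z)$ and $\E[Q_sg(y+Z)]=\tau H_\tau g(y+s)$. Therefore
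\begin{equation}\label{eq:score}
\sqrt\tau\,\nabla_sH_\tau g(y)=\E[\xi_s\,g(y+Z)].
\end{equation}
We also use the pointwise inequalities
\begin{equation}\label{eq:poincare}
\tau|\nabla H_\tau g|^2\le H_\tau|g|^2-|H_\tau g|^2\le\tau H_\tau|\nabla g|^2 .
\end{equation}
They follow from Jensen's inequality, because the middle term equals $\int_0^\tau H_u|\nabla H_{\tau-u}g|^2\,du$ and $\nabla$ commutes with $H_u$.

\begin{lemma}[Poisson sums]\label{lem:poisson}
Let $a\in\C^S$.
\begin{enumerate}[label=(\roman*)]
\item If $|a|\le1$ and $\max_s|a_s|\le6\sqrt\tau$, then $\E|\sum_sa_s\xi_s|^q\le C_q|a|^2$ for every $q\ge2$.
\item For every character $\eta$, $\ \E|\sum_sa_s\xi_s(\eta(Z)-\eta(s))|^2\le6\tau\psi(\eta)|a|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We may take $a$ real. For $\zeta=\sum_sa_s\xi_s$,
\[
\log\E e^{\pm\zeta}=\sum_s\tau\big(e^{\pm a_s/\sqrt\tau}-1\mp a_s/\sqrt\tau\big)\le e^6|a|^2.
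\]
So $\E\cosh\zeta-1\le C|a|^2$, and $|\zeta|^q\le C_q(\cosh\zeta-1)$.

(ii) Differentiating the generating function of the Poisson law gives
\[
\E[\xi_s\xi_{s'}\eta(Z)]=e^{-\tau\psi(\eta)}\big(\eta(s)\one_{s=s'}+\tau(\eta(s)-1)(\eta(s')-1)\big).
\]
The quantity to be estimated is $2|a|^2-2\operatorname{Re}\sum_{s,s'}a_s\overline{a_{s'}\eta(s')}\,\E[\xi_s\xi_{s'}\eta(Z)]$. By Cauchy--Schwarz it is at most $2(1-e^{-\tau\psi(\eta)})|a|^2+4\tau\psi(\eta)|a|^2$.
\end{proof}

\subsection{A random walk through the scales}

Fix $t_0>0$ and put $t_k=2^{-k}t_0$. For $k\ge1$ let $\eps_k$ be uniform on $[-1,1]$, and let $h_k=(2+\eps_k)t_k$. Given $\eps_k$, let $(Q_{k,s})_{s\in S}$ be independent Poisson variables of mean $h_k$, and put $Z_k=\sum_sQ_{k,s}s$.

We realize $(\eps_k,(Q_{k,s})_s)$ as a measurable function of the increment $W_k-W_{k-1}$ of a real Brownian motion $W$. In particular the steps are independent. Let $X_0$ be uniform on $G$ and independent of $W$, and set $X_k=X_{k-1}+Z_k$. Almost surely only finitely many steps are nonzero, so $X_\infty=\lim X_k$ exists. Each $X_k$, $k\le\infty$, is uniform and independent of $W$.

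For real $u\ge0$ and integers $k\ge0$ consider the completed $\sigma$-fields
\[
\cF_u=\sigma(X_0,\ W_v:v\le u),\qquad \cG_k=\sigma(X_k,\ W_v-W_k:v\ge k),
\]
and write $\E_u=\E[\,\cdot\,|\cF_u]$. The only purpose of $W$ is to make all $(\cF_u)$-martingales continuous. The $\cG_k$ decrease with $k$.

Let $\Pp^x,\E^x$ denote conditioning on $X_\infty=x$. Under $\Pp^x$ the process $W$ keeps its law and $X_k=x-\sum_{l>k}Z_l$. Moreover $\{X_\infty=x\}\in\cG_k$, and $\cF_k,\cG_k$ are independent given $X_k$. Consequently
\begin{equation}\label{eq:backward}
Z_k\text{ and }X_k\text{ are independent under }\Pp^x,\qquad \Pp^x(A\,|\,\cG_k)=\Pp(A\,|\,X_k)\ \text{ for }A\in\cF_k .
\end{equation}
Finally let $\tau_k=\sum_{l>k}h_l\in[t_k,3t_k]$ and $P_k=\E H_{\tau_k}$, so that $\E_kg(X_\infty)=P_kg(X_k)$.

\subsection{Representation of the Riesz vector}

Fix $f:G\to\C$. For a character $\chi$ define
\[
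M_k^\chi=P_k(\chi f)(X_k)=\E_k[(\chi f)(X_\infty)],\qquad V_k^\chi=\sqrt{t_k}\,\nabla P_k(\chi f)(X_k)\in\C^S .
\]
Since $|V_k^\chi|\le2\sqrt{t_k|S|}\,\|f\|_\infty$, the series over $k$ below converge absolutely. Put $\xi_{k,s}=\sqrt{t_k}\,(Q_{k+1,s}-h_{k+1})/h_{k+1}$. For fixed $k$ these variables are independent of $\cF_k$, centred and orthogonal, with variances at most $2$. From $P_k=(\E H_{h_{k+1}})P_{k+1}$, \eqref{eq:score} and Bessel's inequality we get
\begin{equation}\label{eq:V}
V_{k,s}^\chi=\E_k\big[\xi_{k,s}(M^\chi_{k+1}-M^\chi_k)\big],\qquad |V_k^\chi|^2\le2\,\E_k|M^\chi_{k+1}-M^\chi_k|^2 .
\end{equation}

\begin{lemma}[Representation]\label{lem:rep}
There is an absolute constant $c_0>0$ such that
\[
c_0\,\vec R(\chi f)(x)=-\lim_{A\to\infty}\int_A^{2A}\E^x\sum_{k\ge0}\eps_{k+1}V_k^\chi\ \frac{dt_0}{t_0}.
\]
\end{lemma}

\begin{proof}
Let $\varphi(u)=\E[\eps_1e^{-u\tau_0/t_0}]\,\E[e^{-u\tau_0/t_0}]$, which does not depend on $t_0$. As $\tau_0/t_0\ge1$ is strictly increasing in $\eps_1$, we have $-e^{-2u}\le\varphi(u)<0$ for $u>0$. By the symmetry of $S$,
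\[
\E^x[\eps_{k+1}V_k^\chi]=\sqrt{t_k}\,\nabla\varphi(t_kL)(\chi f)(x).
\]
The integral in the statement is therefore $\int_0^{2A}\nabla\varphi(tL)(\chi f)(x)\,t^{-1/2}dt$. Expanding in characters proves the lemma with $c_0=-\int_0^\infty\varphi(u)u^{-1/2}du$.
\end{proof}

\section{Splitting of the gradient}\label{sec:split}

Fix $1<p<\infty$ and put
\[
r=\min\Big(\frac32,\frac{1+p}2\Big),\qquad r'=\frac r{r-1}.
\]
\emph{From here on, positive constants $c,C,C_1,\dots$ depend only on $r$. They are absolute when $p\ge2$.} Let
\[
F_u=\big(\E_u|f(X_\infty)|^r\big)^{1/r},\qquad F_k^*=\sup_{u\ge k}F_u,\qquad F^*=F_0^*.
\]
Doob's inequality gives $\|F^*\|_p\le C\|f\|_p$. Consider the nonnegative martingales $g_k=P_k|f|(X_k)\le F_k$ and $g_k^s=P_k|f|(X_k+s)$. We discard the directions in which $P_k|f|$ rises steeply, and define vectors $T_k^\chi$ and $b_k$ by
\[
T^\chi_{k,s}=V^\chi_{k,s}\,\one_{\{g_k^s\le2F_k\}},\qquad b_{k,s}=\sqrt{t_k}\,g_k^s\,\one_{\{g_k^s>2g_k\}}.
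\]
The retained directions do not depend on $\chi$. Since $|V^\chi_{k,s}|\le\sqrt{t_k}(g_k^s+g_k)$,
\begin{equation}\label{eq:coord}
|T^\chi_{k,s}|\le3\sqrt{t_k}\,F_k,\qquad |V^\chi_{k,s}-T^\chi_{k,s}|\le2b_{k,s}.
\end{equation}
Set
\[
\cT f(x)=\max_{\chi}\E^x\Big|\sum_{k\ge0}\eps_{k+1}T_k^\chi\Big|,\qquad B=\Big|\sum_{k\ge0}b_k\Big| .
\]
Lemma~\ref{lem:rep}, \eqref{eq:coord} and Minkowski's inequality give
\begin{equation}\label{eq:reduction}
\|\cC f\|_p\le C\sup_{t_0>0}\big(\|\cT f\|_p+\|B\|_p\big).
\end{equation}

\subsection{Steep directions}

The term $B$ contains no modulation. It is the only source of the loss for $p<2$.

\begin{proposition}\label{prop:steep}
If $p=2$ or $p\ge4$, then $\|B\|_p\le Cp\|f\|_p$. If $1<p<2$, then $\|B\|_p\le C|S|^{1/p-1/2}\|f\|_p$.
\end{proposition}

\begin{proof}
We use the Garsia--Neveu lemma \cite{Ga73}: if $(A_k)$ is adapted and nondecreasing, $A_{-1}=0$, and $\E_j(A_\infty-A_{j-1})\le\E_jY$ for all $j\ge0$, then $\|A_\infty\|_p\le p\|Y\|_p$.

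The martingale property of $g^s$ gives $\E_k\sum_{l\ge k}b_{l,s}\le4\sqrt{t_k}\,g_k^s$. Also $b_{k,s}\le2\sqrt{t_k}|g_k^s-g_k|$, so \eqref{eq:V} for the function $|f|$ yields $|b_k|^2\le8\E_k|g_{k+1}-g_k|^2$. Hence
\[
\E_j\Big|\sum_{k\ge j}b_k\Big|^2\le2\,\E_j\sum_{k\ge j}\sum_sb_{k,s}\sum_{l\ge k}b_{l,s}\le8\,\E_j\sum_{k\ge j}|b_k|^2\le64\,\E_j|f(X_\infty)|^2 .
\]
This settles $p=2$. For $p\ge4$ apply the Garsia--Neveu lemma with $A_k=|\sum_{l\le k}b_l|$ and $Y=8\sup_j(\E_j|f(X_\infty)|^2)^{1/2}$, and then Doob's inequality.

Let $p<2$. Put $J_k=\{s:g_k^s<g_k/2\}$ and $b'_{k,s}=\sqrt{t_k}\,g_k\one_{\{s\in J_k\}}$. Translating $X_0$ by $-s$ shows that $\sum_kb_{k,s}$ has the law of $\sum_kb'_{k,-s}$. Thus
\[
\E B^p\le\sum_s\E\Big(\sum_kb_{k,s}\Big)^p=\E\sum_s\Big(\sum_kb'_{k,s}\Big)^p\le|S|^{1-p/2}\,\E\Big|\sum_kb_k'\Big|^p .
\]
Since $\sum_{l\ge k}b'_{l,s}\le4\sqrt{t_k}F^*$, we have $|\sum_kb'_k|^2\le8F^*\sum_kt_k|J_k|g_k$. By Cauchy--Schwarz it suffices to prove
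\begin{equation}\label{eq:light}
\Big\|\sum_kt_k|J_k|g_k\Big\|_p\le C\|F^*\|_p .
\end{equation}
Let $\zeta=-\frac14\sqrt{t_k}\sum_{s\in J_k}\xi_{k,s}$. By \eqref{eq:V}, $\E_k[g_{k+1}\zeta]=\frac14t_k\sum_{s\in J_k}(g_k-g_k^s)\ge\frac18t_k|J_k|g_k$. Using $e^{-v}-1+v\le v^2/2$ for $v\ge0$ and $h_{k+1}\ge t_k/2$, we find $\log\E_ke^\zeta\le\frac1{16}t_k|J_k|$. The variational formula for entropy now gives
\[
\E_k[g_{k+1}\log g_{k+1}]-g_k\log g_k\ \ge\ \E_k[g_{k+1}\zeta]-g_k\log\E_ke^\zeta\ \ge\ \tfrac1{16}t_k|J_k|g_k .
\]
Sum over $k\ge j$ and write $g_\infty=|f(X_\infty)|$. Where $g_j>0$, the inequality $v\log v\le v^r/(r-1)$ gives
\[
\frac1{16}\E_j\sum_{k\ge j}t_k|J_k|g_k\le\E_j\Big[g_\infty\log\frac{g_\infty}{F_j}\Big]+g_j\log\frac{F_j}{g_j}\le\frac{F_j}{r-1}+F_j\le C\,\E_jF^* .
\]
Where $g_j=0$ the left side vanishes. The Garsia--Neveu lemma proves \eqref{eq:light}.
\end{proof}

\subsection{Local estimates in the retained directions}

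For $k\le u\le k+1$ define the \emph{size} of the frequency $\chi$ by
\[
\sigma^\chi_{k,u}=\big(\E_u|M^\chi_{k+1}|^r\big)^{1/r}\le F_u,\qquad \sigma_k^\chi=\max_{k\le u\le k+1}\sigma^\chi_{k,u},
\]
and put $v_k^\chi=\E_k|M_{k+1}^\chi|^r-|M_k^\chi|^r\ge0$. Both $\sigma_k^\chi$ and $F_k^*$ are $\cG_k$-measurable, since for $u\in[k,k+1]$ the variables $\sigma^\chi_{k,u}$ and $F_u$ are functions of $X_k$ and $W_u-W_k$.

\begin{lemma}[One step]\label{lem:step}
We have $|T_k^\chi|^2\le CF_k^{2-r}v_k^\chi$. In particular
\[
|T_k^\chi|\le CF_k^{1-r/2}(\sigma^\chi_{k,k})^{r/2}\le CF_k .
\]
\end{lemma}

\begin{proof}
Condition on $\cF_k$. If $F_k=0$ then $T_k^\chi=0$, so by homogeneity assume $F_k=1$. Write $T=T^\chi_k$, $m=M^\chi_{k+1}-M^\chi_k$, $\Gamma=\max(1,|T|)$ and $\zeta=\Gamma^{-1}\sum_s\overline{T_s}\,\xi_{k,s}$. By \eqref{eq:coord} we may apply Lemma~\ref{lem:poisson}(i) conditionally on $h_{k+1}$. Together with \eqref{eq:V} this gives
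\[
\E_k|\zeta|^q\le C_q|T|^2/\Gamma^2\quad(q\ge2),\qquad |T|^2/\Gamma=\E_k[\zeta m].
\]
As $\E_k|m|^r\le2^r$, H\"older's inequality shows that $|T|^2/\Gamma\le C$, whence $\Gamma\le C$. Let $w=\E_k\min(|m|^2,|m|^r)$. Applying H\"older's inequality separately on $\{|m|\le1\}$ and $\{|m|>1\}$ gives
\[
|T|^2\le C\big(|T|w^{1/2}+|T|^{2/r'}w^{1/r}\big),
\]
so $|T|^2\le Cw$. The Hessian of $|z|^r$ on $\C\setminus\{0\}$ is at least $r(r-1)|z|^{r-2}$, and $|M_k^\chi|\le1$. Taylor's formula therefore yields $v_k^\chi\ge c\,\E_k[|m|^2(1+|m|)^{r-2}]\ge cw$.
\end{proof}

For a character $\eta$ let $\mathcal D_\eta$ be the unitary map $(a_s)\mapsto(\eta(s)a_s)$ of $\C^S$.

\begin{lemma}[Change of frequency]\label{lem:change}
Let $\eta=\theta\bar\chi$ and suppose that $t_kd(\theta,\chi)^2\le\delta\le1$. Then
\[
\big|T_k^\theta-\eta(X_k)\mathcal D_\eta T_k^\chi\big|\le C\delta^cF_k,\qquad \sigma_k^\chi\le\sigma_k^\theta+C\delta^cF_k^* .
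\]
\end{lemma}

\begin{proof}
For the first bound fix $X_k=y$ and assume again $F_k=1$. Let $\Xi$ be the vector to be estimated. It satisfies $|\Xi_s|\le6\sqrt{t_k}$. Give $\tau$ the law of $\tau_k$ and, given $\tau$, take $Z,\xi_s$ as in \eqref{eq:score}. Then $\E|f(y+Z)|^r=1$, and in each retained direction
\[
\Xi_s=\eta(y)\,\E\big[\sqrt{t_k/\tau}\ \xi_s\,(\eta(Z)-\eta(s))\,(\chi f)(y+Z)\big].
\]
Put $a=\overline\Xi/\max(1,|\Xi|)$ and $\zeta=\sqrt{t_k/\tau}\sum_sa_s\xi_s(\eta(Z)-\eta(s))$. Lemma~\ref{lem:poisson}(ii) gives $\|\zeta\|_2^2\le6\delta$. Part (i), for $a$ and for $\mathcal D_\eta a$, gives $\|\zeta\|_{2r'}\le C$. By H\"older's inequality, $\min(|\Xi|,|\Xi|^2)\le\|\zeta\|_{r'}\le C\delta^c$. The first bound follows after halving $c$.

For the second bound, note that $\E|\eta(X_\infty-X_{k+1})-1|^2\le3\delta$. H\"older's inequality then gives $|M_{k+1}^\theta-\eta(X_{k+1})M_{k+1}^\chi|\le C\delta^{1/r'}F_{k+1}$. Take conditional $L^r$ norms given $\cF_u$.
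\end{proof}

\section{Selected frequencies and maximal estimates}

Our aim in this section is the following bound, which holds for all $1<p<\infty$.

\begin{theorem}\label{thm:regular}
For all $G$, $S$ and $t_0$ we have $\|\cT f\|_p\le Cp\,\|f\|_p$.
\end{theorem}

In the next four subsections we fix a level $0<\alpha\le\frac14$ and an integer $N\ge2$, and write
\[
f_\alpha=f\one_{\{|f|>\alpha/2\}},\qquad \mu_\alpha=\alpha^{-r}\|f_\alpha\|_r^r,\qquad \rho=\tfrac12\alpha^{r'}.
\]

\subsection{Selection and counting}

\begin{lemma}\label{lem:select}
There are stopping times $\kappa_1\le\dots\le\kappa_N$ with values in $\{1,2,\dots,\infty\}$ and $\cF_{\kappa_i}$-measurable characters $\chi_i$ with the following properties, where $\nu=\#\{i:\kappa_i<\infty\}$.
\begin{enumerate}[label=(\roman*)]
\item If $\nu<N$ and $\sigma_l^\theta\ge\alpha$ for a character $\theta$ and some $l<k$, then there is an $i$ with $\kappa_i\le k$ and $t_kd(\theta,\chi_i)^2\le\log N$.
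\item $\E\nu\le CN^{2-r}\mu_\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
Order the pairs $(k,u)$, $k\le u\le k+1$, lexicographically, and put $(k_0,u_0)=(0,0)$. For $1\le i\le N$ let $(k_i,u_i)$ be the first pair, not before $(k_{i-1},u_{i-1})$, at which some $\chi$ satisfies
\[
\sigma^\chi_{k,u}\ge\alpha\qquad\text{and}\qquad t_{k+1}d(\chi,\chi_j)^2>\log N\ \text{ for all }1\le j<i .
\]
Let $\chi_i$ be the first such $\chi$ in a fixed ordering of $\widehat G$, and let $\kappa_i=k_i+1$. If there is no such pair, put $\kappa_i=\dots=\kappa_N=\infty$. Because $\widehat G$ is finite and $\sigma^\chi_{k,u}$ is continuous in $u$, this is well defined, $u_i$ is a stopping time, and $(k_i,\chi_i)$ is $\cF_{u_i}$-measurable. Property (i) holds by construction, as $t_k\le t_{l+1}$.

For $g:G\to\C$ put $c_i(g)=\one_{\{\kappa_i<\infty\}}\E_{\kappa_i}[(\chi_ig)(X_\infty)]$. If $j<i$ and $\kappa_i<\infty$, then
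\[
\big|\E_{\kappa_i}(\chi_i\bar\chi_j)(X_\infty)\big|\le e^{-t_{\kappa_i}d(\chi_i,\chi_j)^2}\le1/N .
\]
Hence
\[
\E\Big|\sum_i\bar c_i\chi_i(X_\infty)\Big|^2\le\E\sum_i|c_i|^2+\frac1N\E\Big(\sum_i|c_i|\Big)^2\le2\,\E\sum_i|c_i|^2 .
\]
Since $\E\sum_i|c_i|^2=\E[g(X_\infty)\sum_i\bar c_i\chi_i(X_\infty)]$, we obtain $\E\sum_i|c_i|^2\le2\|g\|_2^2$. Trivially $\E\sum_i|c_i|\le N\|g\|_1$. The map $g\mapsto(c_i(g))_i$ is linear, so the Riesz--Thorin theorem gives
\[
\E\sum_i|c_i(g)|^r\le2N^{2-r}\|g\|_r^r .
\]
On $\{\kappa_i<\infty\}$ we have $\E_{u_i}|c_i(f)|^r\ge\alpha^r$ and $|c_i(f-f_\alpha)|\le\alpha/2$. By Minkowski's inequality, $\E|c_i(f_\alpha)|^r\ge(\alpha/2)^r\,\Pp(\kappa_i<\infty)$. Summing over $i$ proves (ii).
\end{proof}

\subsection{Estimate along one frequency}

For a finite nonempty interval $I$ of integers let
\[
\Theta_I^\chi=\max\Big(1,\ \max_{k\in I}F_k,\ \alpha^{-1}\max_{k\in I}\sigma_k^\chi\Big).
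\]

\begin{lemma}\label{lem:tree}
Let $\kappa$ be a stopping time with values in $\{0,1,\dots,\infty\}$ and $\chi$ an $\cF_\kappa$-measurable character. Let $(U_k)_{k\ge\kappa}$ be an adapted scalar process with $|U_k|=1$. Put
\[
\cZ=\sup_{I\subset[\kappa,\infty)}\frac{\big|\sum_{k\in I}\eps_{k+1}U_kT_k^\chi\big|}{\alpha^{r/2}\,\Theta_I^\chi},
\]
with $\cZ=0$ if $\kappa=\infty$. Then for $z\ge C$,
\[
\Pp(\cZ>z)\le Ce^{-cz}\alpha^{-r}\,\E\big[\one_{\{\kappa<\infty\}}|f(X_\infty)|^r\big].
\]
\end{lemma}

\begin{proof}
We omit the superscript $\chi$. Fix $\Lambda\in\{1,2,4,\dots\}$ and put $\beta=\alpha^{r/2}\Lambda$. Define
\[
y_k=\eps_{k+1}U_kT_k\,\one_{\{k\ge\kappa,\ F_k\le\Lambda,\ \sigma_{k,k}\le\alpha\Lambda\}},\qquad Y_k=\sum_{l<k}y_l .
\]
Then $Y$ is a martingale. By Lemma~\ref{lem:step}, $|y_k|\le C\beta$ and $|y_k|^2\le C\Lambda^{2-r}v_k\one_{\{k\ge\kappa\}}$. Let $\gamma_0=0$ and let $\gamma_{j+1}$ be the first $k>\gamma_j$ with $|Y_k-Y_{\gamma_j}|>\beta$. By orthogonality of the increments and telescoping of the $v_k$,
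\begin{equation}\label{eq:blocks}
\sum_{j\ge1}\Pp(\gamma_j<\infty)\le\beta^{-2}\E|Y_\infty|^2\le C(\alpha\Lambda)^{-r}\,\E\big[\one_{\{\kappa<\infty\}}|f(X_\infty)|^r\big].
\end{equation}

Fix $j\ge1$, so that $\gamma_j\ge\kappa$. Let $\iota_k$ be the indicator of the event
\[
k\ge\gamma_j,\qquad \sigma_l\le\alpha\Lambda\ \text{ for }\gamma_j\le l<k,\qquad \sigma_{k,k}\le\alpha\Lambda .
\]
It is $\cF_k$-measurable, and $\{k:\iota_k=1\}$ is an interval. When $\iota_k=1$, let $w_k$ be the value of the continuous martingale $u\mapsto\sigma_{k,u}^r$ at the time $\inf\{u:\sigma_{k,u}>\alpha\Lambda\}\wedge(k+1)$. Then
\[
w_k\le(\alpha\Lambda)^r,\qquad \E_kw_k=|M_k|^r+v_k,\qquad w_k=|M_{k+1}|^r\ \text{ if also }\iota_{k+1}=1 .
\]
The sums $\sum_{l\le k\le l'}\iota_k(w_k-|M_k|^r)$ telescope and are at most $(\alpha\Lambda)^r$. So for every $l$,
\[
\E_l\sum_{k\ge l}\iota_k|y_k|^2\le C\Lambda^{2-r}\,\E_l\sum_{k\ge l}\iota_kv_k\le C\beta^2 .
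\]
By Doob's $L^2$ inequality, after any stopping time the martingale $\sum_k\iota_ky_k$ moves by more than a large multiple of $\beta$ with conditional probability at most $\frac12$. Its steps are at most $C\beta$. Iterating, as in the John--Nirenberg inequality, its maximal function exceeds $z\beta$ with probability at most $Ce^{-cz}\Pp(\gamma_j<\infty)$.

Suppose that this happens for no $j\ge1$, and let $I=[a,b)\subset[\kappa,\infty)$ satisfy $\Theta_I\le\Lambda$. The sum over $I$ equals $Y_b-Y_a$. If no $\gamma_j$ lies in $(a,b]$, then $|Y_b-Y_a|\le2\beta$. Otherwise take the first such $\gamma_j$. Then $|Y_{\gamma_j}-Y_a|\le C\beta$, and $\iota_k=1$ on $[\gamma_j,b)$. In both cases $|Y_b-Y_a|\le(z+C)\beta$.

For every $I$ there is a $\Lambda$ with $\Theta_I\le\Lambda<2\Theta_I$. Summing the exceptional probabilities over $j$ and $\Lambda$ by means of \eqref{eq:blocks} finishes the proof.
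\end{proof}

\subsection{Correction of the phases}\label{sec:phases}

We shall replace a frequency $\theta$, which depends on the endpoint $X_\infty$, by a nearby $\chi_i$. By Lemma~\ref{lem:change} this produces the factors $(\theta\bar\chi_i)(X_k)$. They are not adapted. Nor need they be nearly constant in $k$ when the dimension is large, because $\theta\bar\chi_i$ depends on both ends of the path and may be correlated with the steps in between. We imitate them by adapted factors, built from the law of the selected frequencies given only the present position.

For $k\ge1$ and $y\in G$ define a deterministic measure on $\widehat G$, of mass at most $N$, by
\[
\pi_{k,y}(E)=\E\big[\#\{i:\kappa_i\le k,\ \chi_i\in E\}\ \big|\ X_k=y\big].
\]
Given a character $\chi$, let $E$ be the smallest ball centred at $\chi$ with $\pi_{k,X_k}(E)\ge\rho/2$. Put
\[
\phi_k(\chi)=\frac{\mathsf m}{|\mathsf m|},\qquad \mathsf m=\frac1{\pi_{k,X_k}(E)}\int_E(\omega\bar\chi)(Z_k)\,d\pi_{k,X_k}(\omega).
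\]
If there is no such ball, or if $\mathsf m=0$, put $\phi_k(\chi)=1$. Whenever $\mathsf m$ is defined, $\phi_k(\chi)$ is a point of the unit circle nearest to it.

The process $U_k^i=\prod_{l=1}^k\phi_l(\chi_i)$, $k\ge\kappa_i$, is adapted. From now on $\cZ$ denotes the maximum over $i\le N$ of the variables of Lemma~\ref{lem:tree} for $(\kappa_i,\chi_i,U^i)$. Since $\alpha^{-r}\E[\nu|f(X_\infty)|^r]\le\E\nu+N\mu_\alpha$, Lemmas~\ref{lem:select} and~\ref{lem:tree} give
\begin{equation}\label{eq:tails}
\Pp(\nu=N)\le CN^{1-r}\mu_\alpha,\qquad \E(\cZ-z)_+^{r'}\le Ce^{-cz}N\mu_\alpha\quad(z\ge C).
\end{equation}

\subsection{Estimate at one level}

In this subsection $x\in G$ is fixed and $\|\cdot\|_{x,q}$ is the norm of $L^q(\Pp^x)$.

\begin{proposition}\label{prop:level}
Suppose that $x$ and $z\ge0$ satisfy
\begin{equation}\label{eq:good}
\|F^*\|_{x,r}\le1,\qquad \Pp^x(\nu=N)\le\rho,\qquad \|(\cZ-z)_+\|_{x,r'}\le\rho\alpha .
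\end{equation}
Let $\theta$ be a character and let $0\le a<b$ be integers such that
\[
\E^x\max_{l\le a}\sigma_l^\theta>2\alpha,\qquad \E^x\max_{l<b}\sigma_l^\theta\le4\alpha .
\]
Then
\[
\E^x\Big|\sum_{a\le l<b}\eps_{l+1}T_l^\theta\Big|\le C\alpha^{r/2}\big(z+\log(N/\alpha)\big).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: some paths select a frequency near $\theta$.} Since $\sigma_l^\theta\le F^*$, H\"older's inequality gives
\[
2\alpha<\alpha+\Pp^x\big(\max_{l\le a}\sigma_l^\theta\ge\alpha\big)^{1/r'},
\]
so this probability is at least $2\rho$. Define $d_0>0$ by $t_{a+1}d_0^2=\log N$, and let
\[
A=\{\kappa_i\le a+1\text{ and }d(\theta,\chi_i)\le d_0\text{ for some }i\}\in\cF_{a+1}.
\]
Lemma~\ref{lem:select}(i) and \eqref{eq:good} give $\Pp^x(A)\ge\rho$.

\emph{Step 2: the late part of the path is almost independent of $A$.} Let $\Phi_k(y)=\Pp(A\,|\,X_k=y)$. For $k\ge a+2$ we have $\Phi_k(y)=\E\Phi_{a+1}(y-Z_{a+2}-\dots-Z_k)$. With $t=t_{a+2}$ it follows that
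\[
\Phi_k=\frac12\int_1^3H_{ut}\widetilde\Phi\,du\qquad\text{for some function }0\le\widetilde\Phi\le1 .
\]
Thus $|\nabla\Phi_k|^2\le1/t$ by \eqref{eq:poincare}, and $|L\Phi_k|=|(H_t-H_{3t})\widetilde\Phi|/(2t)\le1/t$. Using \eqref{eq:poincare} again, for $\tau\le3t_k$,
\[
H_\tau\big(|\Phi_k-\Phi_k(x)|^2\big)(x)\le\frac\tau t+\Big(\frac\tau t\Big)^2\le C2^{a-k}.
\]
Under $\Pp^x$ the variable $\Phi_k(X_k)$ therefore has variance at most $C2^{a-k}$. By \eqref{eq:backward} its mean is $\Pp^x(A)\ge\rho$. Hence
\begin{equation}\label{eq:cheb}
\Pp^x\big(\Phi_k(X_k)<\rho/2\big)\le C\rho^{-2}2^{a-k}.
\end{equation}
Let $\ell=\lceil C_1\log(N/\alpha)\rceil$, with $C_1$ to be chosen. Let $K$ be the least $k\ge a+\ell$ such that $\Phi_l(X_l)\ge\rho/2$ for all $l\ge k$. Then $\{K\le k\}\in\cG_k$, and $\Pp^x(K>k)\le C\rho^{-2}2^{a-k}$ for $k\ge a+\ell$ by \eqref{eq:cheb}.

\emph{Step 3: the error terms.} Put $\delta_l=t_ld_0^2=2^{a+1-l}\log N$. With $c$ from Lemma~\ref{lem:change}, let
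\[
e_l=\frac4\rho\int_{d(\theta,\omega)\le3d_0}|\theta(Z_l)-\omega(Z_l)|\,d\pi_{l,X_l}(\omega),\qquad \mathcal E_k=\sum_{l\ge k}\Big(\delta_l^c+\sum_{j>l}e_j\Big).
\]
For a fixed $\omega$ in this ball, $\E^x|\theta(Z_l)-\omega(Z_l)|^2\le54\delta_l$. By \eqref{eq:backward}, $Z_l$ is independent of the measure $\pi_{l,X_l}$ under $\Pp^x$. Conditioning on $X_l$ and using Minkowski's inequality, we get $\|e_l\|_{x,r'}\le CN\rho^{-1}\delta_l^{1/r'}$.

All these bounds decay geometrically in $l-a$ and are polynomial in $N/\alpha$. We may thus fix $C_1$, depending only on $r$, so that $\ell\ge2$,
\begin{equation}\label{eq:errors}
\|K-a-\ell\|_{x,r'}\le\alpha,\qquad \|\mathcal E_{a+\ell}\|_{x,r'}\le\alpha,
\end{equation}
and so that for $l\ge a+\ell$ Lemma~\ref{lem:change} applies with $\delta=\delta_l\le1$ and $C\delta_l^c\le\alpha$.

\emph{Step 4: a bound on the event $A$.} For $a\le k<b$ put
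\[
\Sigma_k=\Big|\sum_{k\le l<b}\eps_{l+1}T_l^\theta\Big|,\qquad \Theta_k=1+2F_k^*+\alpha^{-1}\max_{k\le l<b}\sigma_l^\theta .
\]
We claim that on $A\cap\{K\le k\}$,
\begin{equation}\label{eq:onA}
\Sigma_k\le\cZ\,\alpha^{r/2}\Theta_k+CF_k^*\mathcal E_k .
\end{equation}
Take $i$ as in the definition of $A$, and write $\chi=\chi_i$, $U=U^i$, $\eta=\theta\bar\chi$. For $j\ge k$, the ball of radius $d_0$ about $\theta$ has $\pi_{j,X_j}$-mass at least $\Phi_j(X_j)\ge\rho/2$. So the ball $E$ defining $\phi_j(\chi)$ exists, has radius at most $2d_0$, and lies within distance $3d_0$ of $\theta$. Therefore
\[
|\eta(Z_j)-\phi_j(\chi)|\le2|\eta(Z_j)-\mathsf m|\le e_j .
\]
For $k\le l<b$ set $q_l=\prod_{l<j\le b}\eta(Z_j)\overline{\phi_j(\chi)}$. Then $|q_l|=1$, $|q_l-1|\le\sum_{j>l}e_j$, and $q_l\,\eta(X_l)=\eta(X_b)\overline{U_b}\,U_l$. Consequently
\[
T_l^\theta=(1-q_l)T_l^\theta+q_l\big(T_l^\theta-\eta(X_l)\mathcal D_\eta T_l^\chi\big)+\eta(X_b)\overline{U_b}\,\mathcal D_\eta\big(U_lT_l^\chi\big).
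\]
By Lemmas~\ref{lem:step} and~\ref{lem:change}, the first two terms contribute at most $CF_k^*\mathcal E_k$ to $\Sigma_k$. In the third term, $\eta(X_b)\overline{U_b}\mathcal D_\eta$ is unitary and does not depend on $l$. As $\kappa_i\le k$, this term contributes at most $\cZ\alpha^{r/2}\Theta^\chi_{[k,b)}$. Finally $\sigma_l^\chi\le\sigma_l^\theta+\alpha F_k^*$ by Lemma~\ref{lem:change}, so $\Theta^\chi_{[k,b)}\le\Theta_k$. This proves \eqref{eq:onA}.

\emph{Step 5: removal of $A$.} Apart from $\cZ$, every variable in \eqref{eq:onA} is $\cG_k$-measurable. Multiply \eqref{eq:onA} by $\one_{A\cap\{K\le k\}}$ and apply $\E^x[\,\cdot\,|\cG_k]$. On $\{K\le k\}$ we may then divide by $\Pp^x(A|\cG_k)=\Phi_k(X_k)\ge\rho/2$. We obtain, $\Pp^x$-almost surely on all of $\{K\le k\}$,
\[
\Sigma_k\le(z+\cZ^\sharp)\alpha^{r/2}\Theta_k+CF_k^*\mathcal E_k,\qquad \cZ^\sharp=\frac2\rho\sup_j\E^x\big[(\cZ-z)_+\,\big|\,\cG_j\big].
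\]
Use this with $k=K$ when $K<b$. Each of the terms with $a\le l<\min(K,b)$ has length at most $C\min(\alpha^{r/2}\Theta_a,F^*)$, by Lemma~\ref{lem:step}. Since $\Theta_k$, $F_k^*$ and $\mathcal E_k$ decrease in $k$,
\[
\Sigma_a\le C(z+\ell+\cZ^\sharp)\,\alpha^{r/2}\Theta_a+CF^*\big(\mathcal E_{a+\ell}+K-a-\ell\big).
\]
The hypotheses give $\E^x\Theta_a\le7$ and $\|\Theta_a\|_{x,r}\le4/\alpha$. Doob's inequality for reversed martingales and \eqref{eq:good} give $\|\cZ^\sharp\|_{x,r'}\le4\alpha$. By H\"older's inequality and \eqref{eq:errors},
\[
\E^x\Sigma_a\le C\alpha^{r/2}(z+\ell+1)+C\alpha,
\]
which proves the proposition.
\end{proof}

\subsection{Summation over the levels}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
For each $m\ge1$ carry out the construction above with
\[
\alpha=\alpha_m=2^{-m-1},\qquad N=\lceil\alpha_m^{-C_2p}\rceil,\qquad z=C_3pm .
\]
By Markov's inequality and \eqref{eq:tails}, the set of $x$ at which one of the last two conditions in \eqref{eq:good} fails has measure at most
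\[
C\big(\rho^{-1}N^{1-r}+(\rho\alpha)^{-r'}e^{-cz}N\big)\mu_\alpha .
\]
Choosing first $C_2$ and then $C_3$, depending only on $r$, we make this at most $\alpha^{p+1}\mu_\alpha$.

Suppose that $x$ satisfies \eqref{eq:good} for every $m$, and let $\theta$ be any character. The numbers $\E^x\max_{l\le k}\sigma_l^\theta$ are nondecreasing in $k$ and at most $1$. So the sets
\[
I_m=\Big\{k:\ 2\alpha_m<\E^x\max_{l\le k}\sigma_l^\theta\le4\alpha_m\Big\}
\]
are disjoint intervals. If $k$ lies in none of them, then $\sigma_k^\theta=0$ and $T_k^\theta=0$, $\Pp^x$-almost surely. Apply Proposition~\ref{prop:level} to each nonempty $I_m$, or to its initial segments if it is infinite. As $\theta$ was arbitrary,
\[
\cT f(x)\le C\sum_{m\ge1}\alpha_m^{r/2}\,pm\le C_4p .
\]
The operator $\cT$ is positively homogeneous. Applying the above to $f/\lambda$, we see that for every $\lambda>0$,
\[
\big|\{\cT f>C_4p\lambda\}\big|\le\big|\{x:\|F^*\|_{x,r}>\lambda\}\big|+\sum_{m\ge1}\alpha_m^{p+1}(\alpha_m\lambda)^{-r}\big\|f\one_{\{|f|>\alpha_m\lambda/2\}}\big\|_r^r ,
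\]
where $|\{\cdot\}|$ is the uniform measure on $G$. Integrate against $p\lambda^{p-1}d\lambda$ and use Jensen's inequality in the first term:
\[
(C_4p)^{-p}\|\cT f\|_p^p\le\|F^*\|_p^p+\frac p{p-r}\,2^{p-r}\,\|f\|_p^p\sum_{m\ge1}\alpha_m\le C^p\|f\|_p^p .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} and of the upper bound in Theorem \ref{thm:below}}\label{sec:proofs}

Combining \eqref{eq:reduction}, Proposition~\ref{prop:steep} and Theorem~\ref{thm:regular}, we obtain on every finite abelian group
\begin{equation}\label{eq:finite}
\|\cC f\|_p\le Cp\,\|f\|_p\quad(p=2\text{ or }p\ge4),\qquad \|\cC f\|_p\le C_p|S|^{\frac1p-\frac12}\|f\|_p\quad(1<p<2),
\end{equation}
with $C$ absolute. The range $2<p<4$ follows by interpolating the linear map $f\mapsto(\vec R(\chi f))_\chi$ from $L^p$ to $L^p(\ell^\infty(\ell^2))$. Note that $p\le2(p-1)$ for $p\ge2$.

For the cube take $G=(\Z/2\Z)^n$ and $S=\{e_1,\dots,e_n\}$. Then $\nabla_{e_j}=-2D_j$ and $L=2\Delta$, so the two definitions of $\vec R$ differ by the factor $-\sqrt2$.

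For $\Z^n$ let $f$ have finite support. Then
\[
\vec R(\chi_\vartheta f)(x)=\int_{(\R/\Z)^n}\mathbf r(\xi)\,\widehat f(\xi-\vartheta)\,e^{2\pi ix\cdot\xi}\,d\xi,
\]
where the symbol $\mathbf r$ is bounded and continuous away from $0$. Take $G=(\Z/j!\,\Z)^n$, $S=\{\pm e_1,\dots,\pm e_n\}$, and periodize $f$. For rational $\vartheta$ and large $j$, the corresponding transform on $G$ is a Riemann sum for this integral, and converges to it as $j\to\infty$. The bounds on $G$ do not depend on the normalization of the measure. They therefore pass to the limit for any finite set of points $x$ and any finite set of rational $\vartheta$. Monotone convergence and continuity in $\vartheta$ give the bounds for $\cC f$. They extend to all $f\in\ell^p(\Z^n)$ by density and Fatou's lemma. \qed

\begin{remark}[Locally compact abelian groups]
Let $G$ be any locally compact abelian group and $S=\{\pm s_1,\dots,\pm s_n\}$. The upper bounds hold for $f\in L^2\cap L^p(G)$ and the maximum over any finite set of characters, with twice the constants of $\Z^n$. Indeed, on $\Z^n$ the operator
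\[
(I-H_A)\vec R=\frac1{\sqrt\pi}\int_0^\infty\big(t^{-1/2}-(t-A)^{-1/2}\one_{\{t>A\}}\big)\nabla H_t\,dt
\]
has a summable kernel, and $|(I-H_A)\vec R(\chi f)|\le\cC f+H_A\cC f$. Characters of $G$ pull back to characters of $\Z^n$ under $e_j\mapsto s_j$. Apply Calder\'on's transference principle \cite{Cal68}, let $A\to\infty$ in $L^2(G)$, and use Fatou's lemma.
\end{remark}

\section{Sharpness of the dependence on \texorpdfstring{$n$}{n} for \texorpdfstring{$p<2$}{p<2}}

It remains to prove the lower bound in Theorem~\ref{thm:below}. We use Lamberton's example \cite{LP98,LP04}. Let $g$ be the indicator of one point of $\Omega$ and let $f=\Delta^{1/2}g$. Then $\vec Rf$ is the gradient of $g$, which has length at least $\frac12$ at each neighbour of that point. There are at least $n$ neighbours, so
\[
\|\cC f\|_p\ge\|\vec Rf\|_{L^p(\Omega;\ell^2)}\ge\tfrac12n^{1/p}\|g\|_p .
\]
On both spaces $\Delta=\lambda(I-P)$, where $P$ is the average over neighbours and $\lambda\le2n$. The absolute values of the Taylor coefficients of $(1-z)^{1/2}$ sum to $2$. Hence $\|f\|_p\le2\sqrt{2n}\,\|g\|_p$, and $\|\cC f\|_p\ge\frac16n^{1/p-1/2}\|f\|_p$. \qed

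\end{document}
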